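\documentclass[11pt,a4paper]{amsart}
\usepackage[a4paper,left=30mm,right=30mm,top=30mm,bottom=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathptmx}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\W}{\mathrm{W}}
\newcommand{\I}{\mathrm{I}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\dx}{\,\mathrm{d}x}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}

\begin{document}

\title[Undecidability of full regularity]{Undecidability of full regularity for minimizers of convex variational integrals}
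\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that smoothness of the minimizer of a regular vectorial variational problem is algorithmically undecidable. In every dimension $n\geq3$ there is a uniformly convex polynomial integrand with rational coefficients for which no algorithm can tell, from a quadratic Dirichlet datum on the unit sphere, whether the unique minimizer is real analytic or has an isolated singularity. The same holds for a rational integrand with bounded second derivatives, and for this class the dimension is optimal. The proof realizes prescribed polynomial differential equations as the evolution of a minimizer across scales, and then encodes Hilbert's tenth problem in such an equation. It follows that the $C^{1,\alpha}$ norms of the smooth minimizers admit no computable bound. We also show that every polynomial flow on a sphere occurs as the blow-up dynamics at an isolated singularity.
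\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Hilbert's nineteenth problem asks whether minimizers of regular analytic variational integrals are analytic. For uniformly convex integrands $F(\nabla u)$ with bounded second derivatives, the answer is affirmative for two independent variables, by the work of Morrey \cite{Morrey}, and for scalar functions, by that of De Giorgi and Nash \cite{DG,Nash}. In the remaining cases it is negative. The first singular minimizer was found by Ne\v cas \cite{Necas}. \v Sver\'ak and Yan gave an example in three dimensions and later non-Lipschitz ones \cite{SY1,SY2}, and Mooney and Savin reached the smallest possible dimensions \cite{MS}.

What survives in the vectorial case is partial regularity. Evans proved it for minimizers of strongly quasiconvex integrals \cite{Evans}. Kristensen and Taheri extended it to a class of strong local minimizers \cite{KT}, and Campos Cordero carried their result up to the boundary \cite{CC}. The singular set of a minimizer is now known to have dimension less than $n$ \cite{KM,DKMS}, while Guerra and Tione have shown that, for polyconvex integrands, it can be non-empty even in the plane \cite{GT}.

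These results leave open whether the singular set of a given minimizer is empty, and other parts of the theory depend on knowing this. The vectorial Weierstrass theorem of Grabovsky and Mengesha \cite{GM} applies to extremals of class $C^1$. Its version in \cite[Theorem 6.1]{CC} applies to Lipschitz extremals whose gradient has vanishing mean oscillation, and it is proved by showing that these are $C^1$. The known criteria for full regularity are sufficient conditions of a rather special kind, such as the radial structure of Uhlenbeck \cite{Uhl} or a bound on the ellipticity ratio \cite{Kosh}; see the survey \cite{Min}. It is natural to ask for a test that is both necessary and sufficient, at least when the integrand and the boundary values are polynomials and the minimizer is unique.

The main result of this paper, Theorem \ref{main}, is that no such test exists. For each $n\geq3$ we construct one uniformly convex polynomial $F$, and a computable sequence of quadratic boundary data on the unit ball, such that the $a$-th minimizer is real analytic if the $a$-th Turing machine halts, and is not differentiable at the origin otherwise. Thus full regularity is undecidable even when there is no dependence on $x$ or $u$, no lack of convexity or uniqueness, and no irregularity in the data.

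We start from the idea of \v Sver\'ak and Yan \cite{SY1,SY2} of making the derivative of $F$ agree with that of a quadratic null Lagrangian along the gradient of a map modelled on $x\otimes x/|x|$. Their maps are homogeneous. We multiply this profile by a vector of amplitudes $q(t)$, where $t=-\log|x|$, and show that one convex integrand can force $q$ to solve a prescribed polynomial differential equation. The minimizer then performs a computation as one zooms in at the origin. Two further points require care. First, $F$ must be a globally convex polynomial that satisfies exact identities along a singular algebraic set. Secondly, the end of the computation must remove the singularity completely, so the same polynomial equation has to lead from the singular regime to an analytic map.

Undecidability is well known for evolution problems. It holds for blow-up of polynomial ordinary differential equations \cite{GBC}, and for reachability questions in potential wells and in Euler flows \cite{Tao,CMP}. To our knowledge, it has not been established before for the regularity of solutions of an elliptic problem. Our encoding of Diophantine equations by sines along a dense curve adapts the method of Richardson \cite{Rich} (see also \cite[Chapter 9]{Mat}). Passing from a polynomial system to a flow on a sphere is also a standard device, used for a similar purpose in \cite{CMP}.

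After the preliminaries, Section \ref{SecMain} contains the statement and proof of the main theorem. In Section \ref{SecEst} we deduce that the smooth minimizers obey no computable a priori estimate. In Section \ref{SecFlow} we show that the blow-ups at an isolated singularity can follow any polynomial flow on a sphere. In particular, an analytic convex problem can have a continuum of tangent maps at one point, none of them homogeneous.

\section{Preliminaries}

Throughout, $n\geq3$ and $B$ is the open unit ball of $\R^n$. We study functionals
\[
\mathcal F(u):=\int_B F(\nabla u)\dx,\qquad u\colon B\to\R^N,
\]
where $F\colon\R^{N\times n}\to\R$ satisfies one of the following hypotheses.
\begin{itemize}
\item[(HP)] $F$ is a polynomial with rational coefficients, and $F''(z)\geq\I$ for every $z$.
\item[(HR)] $F$ is a quotient of two polynomials with rational coefficients, the denominator has no real zeros, and $\I\leq F''(z)\leq\Lambda\I$ for every $z$ and some $\Lambda<\infty$.
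\end{itemize}
In both cases $F$ is real analytic and is specified by finitely many integers. An integrand satisfying (HR) also satisfies the standard hypotheses (H0)--(H2) of \cite{CC} with $p=2$.

\begin{notation}
We write $\langle\cdot,\cdot\rangle$ and $|\cdot|$ for the Euclidean product and norm, and $\|\cdot\|$ for the operator norm. The target space will be $\R^N=\R^m\otimes\R^n\otimes\R^n$, so that $N=mn^2$. Maps have components $u^\alpha_{ij}$, and gradients have components $z^\alpha_{ijk}=\partial_ku^\alpha_{ij}$, where $1\leq\alpha\leq m$ and $1\leq i,j,k\leq n$. For $q\in\R^m$ we put
\[
g_q(x):=q\otimes x\otimes x,\qquad\text{that is,}\qquad (g_q)^\alpha_{ij}(x)=q^\alpha x_ix_j .
\]
\end{notation}

\begin{definition}
A Lipschitz map $u$ is an \textbf{$F$-extremal} if $\int_B\langle F'(\nabla u),\nabla\varphi\rangle\dx=0$ for all $\varphi\in C_c^\infty(B,\R^N)$. It is \textbf{the minimizer with datum $g$} if $u=g$ on $\partial B$ and $\mathcal F(u+\varphi)>\mathcal F(u)$ for every non-zero $\varphi\in\W^{1,1}_0(B,\R^N)$.
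\end{definition}

If $F''\geq\I$, every Lipschitz $F$-extremal is the minimizer for its own boundary values. Indeed, $F'(\nabla u)$ is bounded, so the Euler--Lagrange equation extends to $\varphi\in\W^{1,1}_0$, and convexity gives
\begin{equation}\label{minimal}
\mathcal F(u+\varphi)\geq\mathcal F(u)+\frac12\int_B|\nabla\varphi|^2\dx .
\end{equation}

We shall use the symmetric bilinear form
\begin{equation}\label{defL}
L(z,\tilde z):=\sum_{\alpha,i,j,k}\bigl(z^\alpha_{ijj}\tilde z^\alpha_{ikk}-z^\alpha_{ijk}\tilde z^\alpha_{ikj}\bigr),\qquad L(z):=L(z,z).
\end{equation}
It is a null Lagrangian: an integration by parts shows that
\begin{equation}\label{null}
\int_BL(\nabla u,\nabla\varphi)\dx=0\qquad\text{for $u$ Lipschitz and }\varphi\in C^\infty_c(B,\R^N).
\end{equation}

Finally, let $\HH\subseteq\N$ be the set of indices of the Turing machines that halt on the empty input. This set is recursively enumerable, and no algorithm decides membership in it. The only deep result that we use is the following theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Mat}.

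\begin{theorem}\label{DPRM}
There are $d\in\N$ and a polynomial $P(a,p_1,\dots,p_d)$ with integer coefficients such that, for every $a\in\N$, we have $a\in\HH$ if and only if $P(a,\nu)=0$ for some $\nu\in\Z^d$.
\end{theorem}

\section{Undecidability of full regularity}\label{SecMain}

\subsection{The undecidability theorem}

\begin{theorem}\label{main}
Let $n\geq3$. There exist $m\in\N$, an integrand $F\colon\R^{N\times n}\to\R$ satisfying \textup{(HP)}, with $N=mn^2$, and a computable sequence $(q_a)_{a\in\N}$ in $\Q^m$ with the following properties. The minimizers $u_a$ with data $g_{q_a}$ exist, are uniformly Lipschitz, and are real analytic in $\overline B\setminus\{0\}$. Moreover,
\begin{itemize}
\item[(a)] if $a\in\HH$, then $u_a$ is real analytic in $\overline B$;
\item[(b)] if $a\notin\HH$, then $u_a$ is not differentiable at $0$, and the mean oscillation of $\nabla u_a$ on $B(0,r)$ is bounded below by a positive constant for $0<r<1$.
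\end{itemize}
In particular, no algorithm decides, given a quadratic polynomial datum with rational coefficients, whether the minimizer of $\mathcal F$ is of class $C^1$. The same statements hold, with the same maps $u_a$, for an integrand satisfying \textup{(HR)}.
\end{theorem}

\begin{remark}
Under (HR), minimizers are analytic in the interior whenever $n\leq2$ or $N=1$, so the restriction $n\geq3$ cannot be removed. The target dimension and the degree of $F$ that we obtain are large, and we make no attempt to reduce them. The polynomial integrand need not have standard growth, which is why we also treat (HR).
\end{remark}

\begin{remark}
By (a) and (b), the conditions $u_a\in C^1$ and $\nabla u_a\in\mathrm{VMO}$, assumed in the sufficiency theorems of \cite{GM,CC}, are both equivalent to $a\in\HH$. So is the condition that $0$ belongs to the regular set $\Omega_0$ of \cite[Theorem 5.1]{CC}. We stress that Theorem \ref{main} concerns individual Dirichlet problems. It does not settle whether one can decide that \emph{all} minimizers of a given integrand are smooth.
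\end{remark}

The proof has three ingredients: an extension theorem for convex polynomials, a construction of minimizers from ordinary differential equations, and a flow that searches for the integer zeros of $P$. We present them in this order.

\subsection{The Extension Theorem}

We begin with smooth functions. Statements of the following kind are standard; compare \cite{SY1,Yan}.

\begin{lemma}\label{smoothext}
Let $K\subseteq\R^D$ be compact and let $F_0\in C^\infty(\R^D)$. Assume that $F_0''>0$ on $K$ and that
\[
\Delta(z,\tilde z):=F_0(\tilde z)-F_0(z)-\langle F_0'(z),\tilde z-z\rangle>0\qquad\text{for all distinct }z,\tilde z\in K.
\]
Then there are a rational $c>0$ and $\tilde F\in C^\infty(\R^D)$ such that $\tilde F=F_0$ near $K$, $\tilde F''\geq c\I$ everywhere, and $\tilde F-2c|\cdot|^2$ is constant outside a ball.
\end{lemma}

\begin{proof}
There are a compact neighbourhood $U$ of $K$ and a rational $c>0$ such that $\Delta(z,\tilde z)\geq c|z-\tilde z|^2$ on $U\times U$. For nearby points this follows from $F_0''>0$, and for the remaining ones from continuity and compactness. Define
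\[
f(\tilde z):=\max\Bigl\{\sup_{z\in U}\bigl(F_0(z)+\langle F_0'(z),\tilde z-z\rangle+c|\tilde z-z|^2\bigr),\ 2c|\tilde z|^2-C\Bigr\}.
\]
If $C$ is large, then $f=F_0$ on $U$. Moreover, $f-c|\cdot|^2$ is convex and $f=2c|\cdot|^2-C$ outside a ball. The mollifications $f_\delta$ of $f$ by a radial kernel satisfy $f_\delta''\geq2c\I$, and they converge to $F_0$ in $C^2$ on compact subsets of the interior of $U$. Let $\chi$ be a cut-off function supported in that interior and equal to $1$ near $K$. Then $\tilde F:=f_\delta+\chi(F_0-f_\delta)$ has the required properties for small $\delta$.
\end{proof}

In the next result we write $z=(\xi,W)\in\R^{D_1}\times\R^{D_2}$. The convexifying effect of high powers of $|\xi|^2$, which we use in the last step, appears in \cite{KS}.

\begin{theorem}[Extension Theorem]\label{extension}
Let $L$ be a quadratic form on $\R^{D_1}\times\R^{D_2}$, let $\Phi\colon\R^{D_1}\to\R^{D_2}$ be a polynomial map, and let $h,h_1,\dots,h_s$ be polynomials on $\R^{D_1}$, all with rational coefficients. Suppose that $h$ has leading part $|\xi|^4$ and no zeros in $\{|\xi|>1\}$. Let
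\[
K:=\{(\xi,\Phi(\xi)):h(\xi)=h_1(\xi)=\dots=h_s(\xi)=0\}
\]
be non-empty, and assume that
\begin{itemize}
\item[(i)] $L(z-\tilde z)>0$ for all distinct $z,\tilde z\in K$;
\item[(ii)] $L\bigl((\eta,\Phi'(\xi)\eta)\bigr)>0$ whenever $(\xi,\Phi(\xi))\in K$, $\eta\neq0$ and $h_j'(\xi)\eta=0$ for $1\leq j\leq s$.
\end{itemize}
Then there is $F$ satisfying \textup{(HP)} such that $F'=\kappa L'$ on $K$ for a constant $\kappa>0$. There is also such an $F$ satisfying \textup{(HR)}.
\end{theorem}

\begin{proof}
It is enough to obtain $F'=L'$ on $K$ and $F''$ bounded below by some positive multiple of $\I$, since we can then multiply $F$ by a rational number.

\step{Step 1. A smooth extension.} The polynomial
\[
\gamma(z):=h(\xi)^2+\sum_{j=1}^sh_j(\xi)^2+|W-\Phi(\xi)|^2
\]
vanishes exactly on the compact set $K$, and it grows at least like a positive power of $|z|$ at infinity. At points of $K$ we have $\gamma'=0$ and $\gamma''\geq0$, and by (ii) the form $L$ is positive definite on the kernel of $\gamma''$. By compactness, $F_0:=L+\lambda\gamma$ satisfies $F_0''>0$ on $K$ for a large integer $\lambda$. On $K$ we also have $F_0=L$ and $F_0'=L'$, so that $\Delta(z,\tilde z)=L(\tilde z-z)$ for $z,\tilde z\in K$. By (i), Lemma \ref{smoothext} applies. Let $\tilde F$ and $c$ be as given there.

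\step{Step 2. The rational integrand.} Put $\chi:=(1+\gamma)^{-k}$. The function $\chi(F_0-\tilde F)$ vanishes on a neighbourhood of $K$ that does not depend on $k$. Outside that neighbourhood $\gamma$ is bounded away from $0$, and the second derivatives of this function are bounded by $Ck^2(1+|z|)^C(1+\gamma)^{-k}$, with $C$ independent of $k$. We may therefore fix $k$ so that $\|(\chi(F_0-\tilde F))''\|\leq c/4$ everywhere, and so that $\chi'$ and $\chi''$ are bounded.

Under stereographic projection, $\tilde F-2c|\cdot|^2$ becomes a smooth function on a sphere. We approximate it there in $C^2$ by polynomials with rational coefficients. The inverse stereographic projection is rational and has bounded first and second derivatives. Hence we obtain rational functions $F_1$, whose denominators are powers of $1+|z|^2$, such that $F_1-\tilde F$ and its first two derivatives are as small as we wish, uniformly on the whole space. For a good enough approximation, the rational function
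\[
F:=\chi F_0+(1-\chi)F_1=\tilde F+\chi(F_0-\tilde F)+(1-\chi)(F_1-\tilde F)
\]
has bounded second derivatives and $F''\geq\frac c2\I$. Since $\chi=1$ and $\chi'=0$ on $K$, we have $F'=L'$ there. This settles the case (HR).

\step{Step 3. The polynomial integrand: convexity for bounded $\xi$.} Choose an integer $R$ such that $|(\xi,\Phi(\xi))|\leq R-1$ for $|\xi|\leq3$. The quotient $(\tilde F-F_0)/\gamma$ is smooth, because its numerator vanishes near $K$. Approximate it in $C^2(\{|z|\leq R+1\})$ by a polynomial $\phi$ with rational coefficients. Then $F_2:=F_0+\phi\gamma$ satisfies $F_2'=L'$ on $K$, and we can arrange that $F_2''\geq\frac c2\I$ for $|z|\leq R+1$.

Let $T_l(z):=(|z|/R)^{2l}$. Since $T_l''\geq2lR^{-2}(|z|/R)^{2l-2}\I$, there is $c_1>0$ such that, for all large $l$,
\begin{equation}\label{F2T}
(F_2+T_l)''(z)\geq4c_1(1+|z|^2)\I\qquad\text{for every }z.
\end{equation}
To restore the derivative on $K$, we subtract
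\[
A_l(\xi,W):=T_l(\xi,\Phi(\xi))+\bigl\langle\partial_WT_l(\xi,\Phi(\xi)),W-\Phi(\xi)\bigr\rangle=:a_l(\xi)+\langle b_l(\xi),W\rangle .
\]
The difference $T_l-A_l$ and its gradient vanish on the graph of $\Phi$. By the choice of $R$, the polynomials $a_l$ and $b_l$ tend to $0$ in $C^2(\{|\xi|\leq3\})$ as $l\to\infty$. For a direction $\zeta=(\eta,\eta_1)$, Young's inequality gives
\begin{align*}
A_l''(z)[\zeta,\zeta]&\leq\bigl(|a_l''|+|W||b_l''|\bigr)|\eta|^2+2|b_l'||\eta||\eta_1|\\
&\leq c_1(1+|z|^2)|\zeta|^2+\rho_l(\xi)|\eta|^2,
\end{align*}
where $\rho_l:=|a_l''|+c_1^{-1}(|b_l''|^2+|b_l'|^2)$. Fix $l$ so large that \eqref{F2T} holds and $\rho_l\leq c_1$ for $|\xi|\leq3$. Then $F_3:=F_2+T_l-A_l$ satisfies $F_3'=L'$ on $K$ and
\begin{equation}\label{F3}
F_3''(z)[\zeta,\zeta]\geq3c_1|\zeta|^2-\rho_l(\xi)|\eta|^2\qquad\text{for all }z,\zeta .
\end{equation}

\step{Step 4. The polynomial integrand: convexity for large $\xi$.} Let $H_j(\xi):=h(\xi)^2(|\xi|/2)^{2j}$. Its gradient vanishes where $h=0$, and $H_j\to0$ in $C^2(\{|\xi|\leq\frac32\})$ as $j\to\infty$. For $|\xi|\geq\frac32$, the assumptions on $h$ imply that $|h|$ is bounded away from $0$ and that $|\xi||(\log h^2)'|+|\xi|^2|(\log h^2)''|\leq C$. Write $\sigma:=\langle\xi,\eta\rangle/|\xi|$. From
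\[
H_j''=H_j\bigl((\log H_j)''+(\log H_j)'\otimes(\log H_j)'\bigr)
\]
we obtain, for $|\xi|\geq\frac32$ and large $j$,
\[
\frac{|\xi|^2}{H_j}H_j''[\eta,\eta]\geq(2j-C)|\eta|^2-4j\sigma^2+2j^2\sigma^2-C^2|\eta|^2\geq j|\eta|^2 .
\]
As $\rho_l$ has polynomial growth, we can fix $j$ such that
\[
H_j''\geq-c_1\I\ \text{ for }|\xi|\leq3,\qquad H_j''\geq\rho_l(\xi)\I\ \text{ for }|\xi|\geq3 .
\]
By \eqref{F3}, the polynomial $F:=F_3+H_j$ satisfies $F''\geq c_1\I$ everywhere, and $F'=L'$ on $K$.
\end{proof}

\subsection{Minimizers governed by an ordinary differential equation}

\begin{definition}
A map $\psi\colon\R^m\to\R^m$ is \textbf{admissible} if it is an odd polynomial with rational coefficients, $\psi'(0)=0$, and
\begin{equation}\label{adm}
\|\psi'(q)\|\leq\frac74,\qquad|\psi(q)|\leq\frac98|q|\qquad\text{for }|q|\leq1 .
\end{equation}
\end{definition}

\begin{theorem}[Realization Theorem]\label{realization}
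Let $\psi$ be admissible, let $J$ be a diagonal $m\times m$ matrix with diagonal entries $\pm1$, and put
\[
\Sigma:=\{q\in\R^m:|q|^4=\langle Jq,q\rangle\}.
\]
There is an integrand $F$ satisfying \textup{(HP)} such that, for every solution $q\colon[0,\infty)\to\Sigma$ of
\begin{equation}\label{ODE}
\dot q=-q-\psi(q),
\end{equation}
the map
\begin{equation}\label{ansatz}
u(x):=q(-\log|x|)\otimes\frac{x\otimes x}{|x|},\qquad u(0):=0,
\end{equation}
is the minimizer with datum $g_{q(0)}$. There is also such an integrand satisfying \textup{(HR)}. Furthermore, $C^{-1}|q(-\log|x|)|\leq|\nabla u(x)|\leq C$ for $x\neq0$, with $C=C(n)$.
\end{theorem}

\begin{proof}
Note that $\Sigma$ lies in the closed unit ball.

\step{Step 1. The gradients lie on a polynomial graph.} For $\xi\in\R^{m\times n}$ let
\[
E(\xi)^\alpha_{ijk}:=\xi^\alpha_j\delta_{ik}+\xi^\alpha_i\delta_{jk}.
\]
Write $r=|x|$, $\omega=x/r$ and $t=-\log r$. By \eqref{ODE} we have $r^2\frac{\mathrm d}{\mathrm dr}(r^{-1}q)=-\dot q-q=\psi(q)$, and hence
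\begin{equation}\label{grad}
\nabla u(x)=E(q\otimes\omega)+\psi(q)\otimes\omega\otimes\omega\otimes\omega,\qquad q=q(t).
\end{equation}
In particular, $u$ is Lipschitz, with a constant depending only on $n$.

The last term of \eqref{grad} is a polynomial in $\xi=q\otimes\omega$. Indeed, each monomial of $\psi$ has odd degree at least three, and
\[
q^{\alpha_1}q^{\alpha_2}q^{\alpha_3}\omega_i\omega_j\omega_k=\xi^{\alpha_1}_i\xi^{\alpha_2}_j\xi^{\alpha_3}_k,\qquad q^\alpha q^\beta=\sum_l\xi^\alpha_l\xi^\beta_l .
\]
After symmetrizing in $i,j,k$, we obtain a polynomial map $\Phi\colon\R^{m\times n}\to\R^{N\times n}$ with rational coefficients, which takes values in tensors symmetric in $i,j,k$ and satisfies
\[
\Phi'(0)=0,\qquad\Phi(q\otimes\omega)=\psi(q)\otimes\omega\otimes\omega\otimes\omega\quad\text{for }|\omega|=1 .
\]
Set $\Theta:=E+\Phi$. The linear map
\[
\Pi(z)^\alpha_k:=\frac1{n-1}\sum_l\bigl(z^\alpha_{kll}-z^\alpha_{llk}\bigr)
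\]
satisfies $\Pi\circ E=\mathrm{id}$ and $\Pi\circ\Phi=0$. Thus $\Pi(\nabla u)=q\otimes\omega$, which proves the lower bound for $|\nabla u|$. Moreover, $z\mapsto(\Pi z,z-E\Pi z)$ is a linear isomorphism onto $\R^{m\times n}\times\ker\Pi$, defined over $\Q$, and it sends $\Theta(\xi)$ to $(\xi,\Phi(\xi))$. We use these coordinates, with a rational basis of $\ker\Pi$, to apply Theorem \ref{extension}. Such a change of coordinates preserves (HP) and (HR) up to a rational factor.

Take $L$ as in \eqref{defL}, $h(\xi):=|\xi|^4-\langle J\xi,\xi\rangle$, and let $h_1,\dots,h_s$ be the $2\times2$ minors of $\xi$. Then
\[
K=\{\Theta(q\otimes\omega):q\in\Sigma,\ |\omega|=1\},
\]
and $\nabla u(x)\in K$ for $x\neq0$.

\step{Step 2. Positivity of $L$ on chords.} We claim that
\begin{equation}\label{chord}
L\bigl(\Theta(\xi)-\Theta(\tilde\xi)\bigr)\geq\frac{15}{32}|\xi-\tilde\xi|^2
\end{equation}
whenever $\xi=q\otimes\omega$ and $\tilde\xi=\tilde q\otimes\tilde\omega$, with $|q|,|\tilde q|\leq1$ and $|\omega|=|\tilde\omega|=1$.

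Let $c:=\langle\omega,\tilde\omega\rangle$. For a single value of the index $\alpha$, direct contraction gives
\begin{align*}
L\bigl(E(\omega),E(\tilde\omega)\bigr)&=(n+1)^2c-(n+3)c=(n-1)(n+2)c,\\
L\bigl(E(\omega),\tilde\omega^{\otimes3}\bigr)&=(n+1)c-2c=(n-1)c,\\
L\bigl(\omega^{\otimes3},\tilde\omega^{\otimes3}\bigr)&=c-c^3 .
\end{align*}
Put $w:=\psi(q)$, $\tilde w:=\psi(\tilde q)$, $\zeta:=w\otimes\omega$ and $\tilde\zeta:=\tilde w\otimes\tilde\omega$. Summing over $\alpha$, we find
\begin{equation}\label{chordid}
\begin{split}
L\bigl(\Theta(\xi)-\Theta(\tilde\xi)\bigr)={}&(n-1)\bigl((n+2)|\xi-\tilde\xi|^2+2\langle\xi-\tilde\xi,\zeta-\tilde\zeta\rangle\bigr)\\
&-2c(1-c^2)\langle w,\tilde w\rangle .
\end{split}
\end{equation}
Now
\[
|\xi-\tilde\xi|^2=\frac{1+c}2|q-\tilde q|^2+\frac{1-c}2|q+\tilde q|^2,
\]
and the same identity holds for $\zeta,\tilde\zeta,w,\tilde w$. Since $\psi$ is odd, the first bound in \eqref{adm} yields $|\zeta-\tilde\zeta|\leq\frac74|\xi-\tilde\xi|$. We also have $|\xi-\tilde\xi|^2\geq2(1-|c|)|q||\tilde q|$, so the second bound in \eqref{adm} yields
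\[
2|c|(1-c^2)|w||\tilde w|\leq\frac{81}{64}|c|(1+|c|)|\xi-\tilde\xi|^2\leq\frac{81}{32}|\xi-\tilde\xi|^2 .
\]
Therefore \eqref{chordid} is at least $\bigl((n-1)(n-\frac32)-\frac{81}{32}\bigr)|\xi-\tilde\xi|^2$. As $n\geq3$, this proves \eqref{chord}, and with it condition (i) of Theorem \ref{extension}.

\step{Step 3. Positivity of $L$ on tangent spaces.} At a matrix $\xi$ of rank one, the common kernel of the $h_j'(\xi)$ is the tangent space to the manifold of rank-one matrices. For $\eta$ in this space, differentiating \eqref{chord} along a curve in the manifold gives $L(\Theta'(\xi)\eta)\geq\frac{15}{32}|\eta|^2$ if $|\xi|<1$. The case $|\xi|=1$ follows by continuity. At $\xi=0$ we have $\Theta'(0)=E$, and $L(E(\eta))=(n-1)(n+2)|\eta|^2$ for every $\eta\in\R^{m\times n}$, by the first contraction above applied to each row. Hence (ii) holds as well.

\step{Step 4. Conclusion.} Theorem \ref{extension} provides $F$, of either type, with $F'=\kappa L'$ on $K$. By \eqref{null},
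\[
\int_B\langle F'(\nabla u),\nabla\varphi\rangle\dx=2\kappa\int_BL(\nabla u,\nabla\varphi)\dx=0\qquad\text{for all }\varphi\in C_c^\infty(B,\R^N).
\]
So $u$ is a Lipschitz $F$-extremal, and the result follows from \eqref{minimal}.
\end{proof}

The next lemma shows that \eqref{adm} leaves room for an arbitrary slow motion.

\begin{lemma}\label{supply}
Let $U,U_1\colon\R^m\to\R^m$ be odd polynomial maps with rational coefficients, with $U'(0)=\I$ and $U_1'(0)=0$. Then there are an integer $l\geq2$ and a rational $\varepsilon>0$ such that
\[
\psi(q):=(1-|q|^2)^lU(q)-q+\varepsilon U_1(q)
\]
is admissible.
\end{lemma}

\begin{proof}
Only \eqref{adm} needs to be checked. Let $S:=|q|^2\leq1$, and first take $\varepsilon=0$. We have $U(q)=q+O(S|q|)$ and $U'(q)=\I+O(S)$. Both $S(1-S)^l$ and $lS^2(1-S)^{l-1}$ are $O(1/l)$, uniformly on $[0,1]$. Hence $|\psi(q)|\leq(1+O(1/l))|q|$ and
\[
\psi'(q)=\bigl((1-S)^l-1\bigr)\I-2l(1-S)^{l-1}q\otimes q+O(1/l).
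\]
The maximum of $lS(1-S)^{l-1}$ on $[0,1]$ is $(1-1/l)^{l-1}$, which tends to $1/e$. Since $1+2/e<\frac74$, both bounds in \eqref{adm} hold with smaller constants when $l$ is large. They then persist for small $\varepsilon$, because $U_1(0)=0$.
\end{proof}

\subsection{A flow that searches for integer zeros}

We denote the coordinates of $y\in\R^k$ by $y_0,\dots,y_{k-1}$, and put $b(y):=y_1^2-y_0^2$.

\begin{lemma}\label{machine}
There are $k\in\N$, a homogeneous polynomial vector field $X$ on $\R^k$ of odd degree at least three, with rational coefficients and $\langle X(y),y\rangle=0$, and a computable sequence of unit vectors $v_a\in\Q^k$, such that the solution of $\mathrm dv/\mathrm ds=X(v)$, $v(0)=v_a$, satisfies:
\begin{itemize}
\item[(a)] if $a\in\HH$, then $b(v(s))\to1$ as $s\to\infty$;
\item[(b)] if $a\notin\HH$, then $b(v(s))<0$ for all $s\geq0$.
\end{itemize}
\end{lemma}

\begin{proof}
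Let $P$ be as in Theorem \ref{DPRM}.

\step{Step 1. From integer to real unknowns.} For $p\in\R^d$ let $M(a,p):=C_0(1+a^2+|p|^2)^{e_0}$. By the mean value theorem, we can choose the positive integers $e_0$ and $C_0$ so that
\begin{equation}\label{M}
\max_i|\nu_i-p_i|\leq\frac{1+|p|}{2M(a,p)}\quad\Longrightarrow\quad|P(a,\nu)-P(a,p)|<\frac12 .
\end{equation}
Define
\[
\Psi(a,\theta,p):=P(a,p)^2+M(a,p)^2\Bigl(1+\cos\theta+\sum_{i=1}^d\sin^2(\theta p_i)\Bigr).
\]
If $a\in\HH$, then $\Psi(a,\pi,\nu)=0$ for some $\nu\in\Z^d$.

Conversely, suppose that $\Psi(a,\theta,p)<\frac14$ with $|\theta|\leq4$, and let $\delta:=\bigl||\theta|-\pi\bigr|\leq\pi$. Since $1+\cos\theta=2\sin^2(\delta/2)\geq2\delta^2/\pi^2$, we have $\delta<\pi/(2M)$. Also $\dist(\theta p_i,\pi\Z)\leq\frac\pi2|\sin(\theta p_i)|<\pi/(4M)$. It follows that $\dist(p_i,\Z)\leq(1+|p|)/(2M)$ for each $i$. As $|P(a,p)|<\frac12$, \eqref{M} shows that $|P(a,\nu)|<1$ at a nearest lattice point $\nu$. So $P(a,\nu)=0$ and $a\in\HH$.

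\step{Step 2. Reduction to one unknown.} For $\tau\geq0$ let
\[
\theta(\tau):=4\sin\tau,\qquad p_i(\tau):=\tau\sin(\tau^{2i+1}),\quad1\leq i\leq d .
\]
We claim that the closure of this curve contains $\{\pi\}\times\Z^d$. Given $\nu\in\Z^d$, take a large $T>|\nu|$ with $4\sin T=\pi$, and put $\tau_0:=T$. On $[\tau_{i-1},\tau_{i-1}+2\pi T^{-2i}]$ the function $\tau^{2i+1}$ increases by at least $2\pi$. We can therefore choose, successively for $i=1,\dots,d$, a point $\tau_i$ in this interval with $p_i(\tau_i)=\nu_i$. Then $\tau_d-\tau_i=O(T^{-2i-2})$, while $|\theta'|\leq4$ and $|p_i'|=O(T^{2i+1})$ on $[\tau_0,\tau_d]$. Hence $(\theta,p)(\tau_d)=(\pi,\nu)+O(1/T)$, and the claim follows on letting $T\to\infty$.

Set $f_a(\tau):=12\Psi(a,\theta(\tau),p(\tau))-1$. Then $f_a(0)$ is a positive integer. If $a\notin\HH$, then $f_a\geq2$ on $[0,\infty)$. If $a\in\HH$, then $\inf f_a=-1$, so $f_a$ has a first zero $\tau_*>0$.

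\step{Step 3. A polynomial system.} Let $Y(\tau)$ be the vector whose first component is $Y_1:=1/f_a$, and whose other components are $a$, $\tau$, the sines and cosines of
\[
\tau^{2i+1}\ \ (0\leq i\leq d),\qquad\theta(\tau),\qquad\theta(\tau)p_i(\tau)\ \ (1\leq i\leq d),
\]
and one further constant $c_a$. The functions $\theta$, $p_i$, $f_a$ and their derivatives are polynomials in the components other than $Y_1$, with integer coefficients independent of $a$. Moreover, $Y_1'=-f_a'Y_1^2$. Thus $Y'=Z(Y)$ for a polynomial map $Z$ with integer coefficients that does not depend on $a$.

All the angles vanish at $\tau=0$, so the initial values other than $c_a$ are rational and computable from $a$. Let $\varrho$ be one plus the sum of their squares, and choose $c_a:=(\varrho-1)/2$. Then $|(1,Y(0))|=(\varrho+1)/2$ is rational.

If $a\notin\HH$, the solution is global and $0<Y_1\leq\frac12$. If $a\in\HH$, then $Y_1\to+\infty$ as $\tau\uparrow\tau_*$, while the other components remain bounded.

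\step{Step 4. Passing to the sphere.} Take an odd integer $D\geq\deg Z$. For $y=(y_0,\hat y)$ define the polynomial maps
\[
\tilde Z(y):=\bigl(0,y_0^DZ(\hat y/y_0)\bigr),\qquad X(y):=|y|^2\tilde Z(y)-\langle\tilde Z(y),y\rangle y .
\]
Then $X$ is homogeneous of degree $D+2$ and $\langle X(y),y\rangle=0$. The curve $v:=(1,Y)/|(1,Y)|$ starts at a rational unit vector $v_a$ and satisfies $\mathrm dv/\mathrm d\tau=v_0^{1-D}X(v)$, where $v_0>0$ is its component of index $0$. So $v$ is an integral curve of $X$ in the time $s:=\int_0^\tau v_0^{1-D}$.

If $a\notin\HH$, then $s\geq\tau$ takes all non-negative values, and $b(v)=v_0^2(Y_1^2-1)<0$. If $a\in\HH$, then $v_0\to0$ and $v_1\to1$ as $\tau\uparrow\tau_*$. Since $\mathrm dv_0/\mathrm ds=-\langle\tilde Z(v),v\rangle v_0$, the component $v_0$ cannot tend to $0$ at a finite value of $s$. Hence $s\to\infty$ as $\tau\uparrow\tau_*$, and (a) follows.
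\end{proof}

\subsection{Proof of Theorem \ref{main}}

We let the direction of the amplitude $q$ follow the flow of Lemma \ref{machine}, while its length moves along a lemniscate through the origin. The sign of $b$ determines whether the length can pass a barrier and decay to $0$.

\begin{proof}[Proof of Theorem \ref{main}]
Let $k$, $X$ and $v_a$ be as in Lemma \ref{machine}. Take $m:=k+1$, write $q=(y,\beta)\in\R^k\times\R$, and let $Jq:=(y,-\beta)$.

\step{Step 1. The equation and the integrand.} Define
\[
V(q):=(1-2|q|^4)q+|q|^2Jq,\qquad G(q):=(1-3|q|^2)^2(1-|q|^2)^l+\varepsilon b(y),
\]
and consider
\begin{equation}\label{ODEmain}
\dot q=-G(q)V(q)+\varepsilon(X(y),0).
\end{equation}
This is \eqref{ODE} for the map $\psi$ of Lemma \ref{supply}, with $U=(1-3|q|^2)^2V$ and $U_1=b(y)V-(X(y),0)$. Fix $l$ and $\varepsilon$ so that $\psi$ is admissible, and let $F$ be either of the integrands given by Theorem \ref{realization}. Let $q(t)$ solve \eqref{ODEmain} with initial value
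\[
q_a:=\Bigl(\frac{10}{17}v_a,\frac6{17}\Bigr).
\]

Put $S:=|q|^2$ and $Q:=\langle Jq,q\rangle$. The field $X$ affects neither quantity, and
\[
\dot S=-2G\bigl((1-2S^2)S+SQ\bigr),\qquad\dot Q=-2G\bigl((1-2S^2)Q+S^2\bigr).
\]
Consequently,
\[
\frac{\mathrm d}{\mathrm dt}(S^2-Q)=-2G\,(1-4S^2)(S^2-Q).
\]
At $t=0$ we have $S=\frac8{17}$ and $Q=\frac{64}{289}=S^2$. Thus $q(t)$ stays in the compact set $\Sigma$ and exists for all $t\geq0$. By Theorem \ref{realization}, the minimizer $u_a$ is given by \eqref{ansatz}. In particular, the $u_a$ are uniformly Lipschitz and analytic in $\overline B\setminus\{0\}$.

On $\Sigma$ the equation for $S$ becomes
\begin{equation}\label{Sdot}
\dot S=-2G(q)\,S(1-S^2).
\end{equation}
Hence $0<S<1$ for all $t$, and $|y|^2=(S+Q)/2\geq S/2$. The $y$-component of $V(q)$ is a multiple of $y$. Therefore, with $v(s)$ as in Lemma \ref{machine},
\begin{equation}\label{clock}
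\frac{y(t)}{|y(t)|}=v(s(t)),\qquad s(t):=\varepsilon\int_0^t|y|^{\deg X-1},\qquad b(y(t))=|y(t)|^2\,b\bigl(v(s(t))\bigr).
\end{equation}

\step{Step 2. If $a\notin\HH$, the origin is singular.} By \eqref{clock}, $b(y(t))<0$ for all $t$. At a time when $S=\frac13$ we would have $G=\varepsilon b(y)<0$, and so $\dot S>0$ by \eqref{Sdot}. Since $S(0)>\frac13$, there can be no first such time. Thus
\begin{equation}\label{lower}
|q(t)|^2>\frac13\qquad\text{for all }t\geq0 .
\end{equation}
The map $u_a$ is even, so if it were differentiable at $0$ its derivative there would vanish. This is impossible, because $u_a(0)=0$ and $|u_a(x)|\geq|x|/\sqrt3$. Moreover, $\nabla u_a$ is odd and so has mean zero on $B(0,r)$, whereas $|\nabla u_a|\geq C^{-1}/\sqrt3$ by Theorem \ref{realization}. This proves (b).

\step{Step 3. If $a\in\HH$, the amplitude tends to zero.} Since $G(0)=1$, there is $\delta\in(0,1)$ such that $G\geq\frac12$ whenever $S\leq\delta$. If $S\leq\delta$ at some time, then $S\to0$ by \eqref{Sdot}. Suppose instead that $S>\delta$ for all $t$. Then $s(t)\to\infty$, and so $b(v(s(t)))\geq\frac12$ for large $t$. For these $t$ we have
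\[
G\geq\varepsilon b(y)\geq\frac{\varepsilon\delta}4,\qquad\dot S\leq-\frac{\varepsilon\delta}2S(1-S^2).
\]
As $S<1$, this again forces $S\to0$, a contradiction. Hence $q(t)\to0$.

\step{Step 4. If $a\in\HH$, the minimizer is analytic.} Since $\psi(q)=O(|q|^3)$, equation \eqref{ODE} gives $\frac{\mathrm d}{\mathrm dt}\log|q|=-1+O(|q|^2)$. By Step 3, $|q|$ decays exponentially. Then $|q|^2$ is integrable, and the same identity shows that $e^tq(t)$ is bounded. Put $\sigma:=e^{-2t}$ and $\phi(\sigma):=e^tq(t)$. For $0<\sigma\leq1$,
\[
\frac{\mathrm d\phi}{\mathrm d\sigma}=\frac{\psi(\sqrt\sigma\,\phi)}{2\sigma^{3/2}} .
\]
The right-hand side is a polynomial in $(\sigma,\phi)$, because $\psi$ is odd and has no linear term. The bounded solution $\phi$ therefore extends analytically across $\sigma=0$. Hence
\begin{equation}\label{analytic}
u_a(x)=\phi(|x|^2)\otimes x\otimes x
\end{equation}
is real analytic in $\overline B$, which proves (a).

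Finally, $a\mapsto q_a$ is computable, so an algorithm deciding whether the minimizer is of class $C^1$ would decide membership in $\HH$.
\end{proof}

\section{Non-computability of a priori estimates}\label{SecEst}

In this section $F$ and $u_a$ are those of Theorem \ref{main}, under either hypothesis. The data $g_{q_a}$ are bounded in every $C^k$ norm, and the minimizers are uniformly Lipschitz. Nevertheless, even those that are known to be analytic cannot be estimated effectively in any better H\"older space.

\begin{corollary}
Let $0<\alpha\leq1$. There is no computable function $\mu\colon\N\to\N$ such that
\[
[\nabla u_a]_{C^{0,\alpha}(B)}\leq\mu(a)\qquad\text{for all }a\in\HH .
\]
\end{corollary}

\begin{proof}
Suppose that $\mu$ exists, and fix an integer $j\geq1/\alpha$. If $a\in\HH$, then $u_a(0)=0$ and $\nabla u_a(0)=0$ by \eqref{analytic}. So $|u_a(x)|\leq\mu(a)|x|^{1+\alpha}$, that is, $|q(t)|\leq\mu(a)e^{-\alpha t}$. At the time $t_a:=4j\mu(a)$ this gives $|q(t_a)|\leq\frac14$. If $a\notin\HH$, then $|q(t_a)|>\frac12$ by \eqref{lower}.

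The solution of the fixed polynomial equation \eqref{ODEmain} stays in the unit ball. Euler's method, with its usual error bound, therefore computes $q(t_a)$ from $a$ to within $\frac1{10}$. This would decide whether $a\in\HH$.
\end{proof}

The roles of the integrand and the datum can also be exchanged.

\begin{corollary}
There is a fixed quadratic datum $g$ for which no algorithm decides, given an integrand satisfying \textup{(HP)}, whether the minimizer with datum $g$ is of class $C^1$. The same holds for integrands satisfying \textup{(HR)} with a fixed $\Lambda$.
\end{corollary}

\begin{proof}
All the vectors $q_a$ have the same length. Let $O_a$ be the orthogonal reflection of $\R^m$ that exchanges $q_a$ and $q_0$, or the identity if $q_a=q_0$. It has rational entries, and we let it act on the index $\alpha$. The integrand $z\mapsto F(O_az)$ is computable from $a$ and satisfies the same hypothesis as $F$, with the same constants. Its minimizer with datum $g_{q_0}$ is $O_au_a$.
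\end{proof}

\section{Polynomial flows as blow-up dynamics}\label{SecFlow}

A \textbf{tangent map} of $u$ at $0$ is a uniform limit on $B$ of rescalings $r_j^{-1}(u(r_j\,\cdot)-u(0))$ with $r_j\to0$. The singular minimizers of \cite{Necas,SY1,SY2,MS} are homogeneous. The planar example of Guerra and Tione \cite{GT} rotates in $\log|x|$, but its integrand is not convex. The Realization Theorem shows that convexity and analyticity allow arbitrary polynomial dynamics.

\begin{theorem}\label{flows}
Let $n\geq3$. Let $X$ be a polynomial vector field on $\R^k$ with rational coefficients that is tangent to the unit sphere $\mathbb S^{k-1}$, and let $\phi_s$ be its flow on that sphere. There are $\varepsilon>0$ and an integrand satisfying \textup{(HP)}, with $N=(k+1)n^2$, such that for every $v\in\mathbb S^{k-1}$ the minimizer with datum $g_{(3v/5,4/5)}$ is
\[
u^v(x)=\Bigl(\frac35\,\phi_{-\varepsilon\log|x|}(v),\frac45\Bigr)\otimes\frac{x\otimes x}{|x|}.
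\]
The same holds with \textup{(HR)}. The origin is the only singular point of $u^v$, and its tangent maps there are exactly the maps $u^w$ with $w$ in the $\omega$-limit set of $v$. Such a map is one-homogeneous if and only if $X(w)=0$.
\end{theorem}

\begin{proof}
Take an odd integer $D\geq\max\{3,\deg X\}$. For $q=(y,\beta)\in\R^k\times\R$ define the odd polynomial map
\[
\tilde X(q):=\Bigl(\frac35\Bigl(\frac{5\beta}4\Bigr)^DX\Bigl(\frac{4y}{3\beta}\Bigr),0\Bigr).
\]
Apply Lemma \ref{supply} with $U(q)=q$ and $U_1=-\tilde X$. On the unit sphere, \eqref{ODE} becomes $\dot q=\varepsilon\tilde X(q)$, and $q(t)=(\frac35\phi_{\varepsilon t}(v),\frac45)$ is a solution. Theorem \ref{realization} with $J=\I$ gives the formula for $u^v$. This map is analytic away from $0$. It is even and $|u^v(x)|=|x|$, so it is not differentiable at $0$.

The formula shows that
\[
r^{-1}u^v(rx)=u^{\phi_{-\varepsilon\log r}(v)}(x)\qquad\text{for }0<r\leq1,\ x\in B .
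\]
The map $v\mapsto u^v$ is continuous and injective from the compact sphere into $C(\overline B,\R^N)$. The remaining assertions follow.
\end{proof}

For example, take for $X$ the rotation of the circle. Then a uniformly convex polynomial integral in three dimensions has a minimizer, with quadratic boundary values, whose tangent maps at its only singular point form a circle, and none of them is homogeneous. Hence Simon's uniqueness theorem for tangent maps at isolated singularities of minimizing harmonic maps into analytic targets \cite{Simon} has no counterpart for general analytic convex integrands.

\end{document}
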